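# Monotonicity of entropy for complex and real polynomials of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that core entropy is monotone in every degree: its sublevel sets in the connectedness locus are connected, and in fact have the Čech cohomology of a point. We also prove Milnor's monotonicity of entropy for real polynomials with no assumption that the critical points are real. Both results come from a new fact about parameter space: removing any union of wakes from the connectedness locus leaves an acyclic set. No rigidity theorem is used.

## 1. Introduction

Let $\mathcal P_d$ be the space of monic centered polynomials of degree $d\ge2$, and $\mathcal C_d$ its connectedness locus. Let $B(f)$ be the set of angles of smooth external rays that land together with another smooth ray, and put
$$h_{\rm core}(f)=\log d\cdot\dim_H B(f).$$
For postcritically finite $f$ this is Thurston's core entropy. For real quadratic maps, entropy is continuous and monotone [MTh]. It is a basic problem to extend both properties.

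### Known results

*Core entropy.* Continuity is due to Tiozzo [T2] and Dudko–Schleicher [DS] for $d=2$, to Gao–Tiozzo [GT] for postcritically finite maps of any degree, and to Gao [G] on all of $\mathcal P_d$. Kewarth has recently studied maxima [K1] and found the Hölder exponent in the unicritical case [K2]. Monotonicity is known along the veins of the Mandelbrot set [Li, T1, Z].

For $d\ge3$ there is no such vein structure to work with. Gao and Tiozzo proposed using core entropy to find the hierarchical structure of $\mathcal C_d$. The main result in this direction is due to Luo and Park [LuP]: a postcritically finite polynomial has core entropy zero if and only if it lies in the main molecule. The whole locus $\mathcal C_d$ is cell-like, by Branner–Hubbard [BH] and Lavaurs [La].

*Real entropy.* Milnor conjectured that the level sets of entropy, called isentropes, are connected for real polynomials with only real critical points. This was proved by Milnor–Tresser [MTr] for cubics and by Bruin–van Strien [BvS] in general; Kozlovski [Ko] gave a simpler proof. The general proofs rely on rigidity for maps with real critical points. Tresser conjectured that non-real critical points may be allowed [BvS, Conjecture 1.2]. This was known only for special families, such as compositions of polynomials with real critical points [Ko].

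### New results

A nonempty compact space is *acyclic* if it has the integral Čech cohomology of a point. In particular it is connected.

**Theorem A (monotonicity of core entropy).** Let $d\ge2$ and $s\ge0$.

1. The set $\{f\in\mathcal C_d:h_{\rm core}(f)\le s\}$ is acyclic, and $\{f\in\mathcal P_d:h_{\rm core}(f)\le s\}$ is connected.
2. Every $f\in\mathcal C_d$ lies together with $z^d$ on a continuum $\mathcal V\subset\mathcal C_d$ such that $h_{\rm core}:\mathcal V\to[0,h_{\rm core}(f)]$ is onto and has connected fibres.

The continua $\mathcal V$ play the role of veins; we do not claim that they are arcs. One cannot replace sublevel sets by level sets. Already for $d=2$, a small positive level meets several limbs and misses the main cardioid.

**Theorem B (monotonicity with non-real critical points).** Let $d\ge2$.

1. Consider all real polynomials of degree $d$ whose leading coefficient has a given sign, acting on $[-\infty,\infty]$. Every isentrope in this space is connected. The same holds in the subspace of maps with connected Julia set.
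2. Fix $e:\{\pm1\}\to\{\pm1\}$. Let $\mathcal Q_d$ be the space of real polynomials of degree at most $d$ that map $[-1,1]$ into itself and agree with $e$ at $\pm1$. For the entropy on $[-1,1]$, every isentrope in $\mathcal Q_d$ is connected and every nonempty closed sublevel set is acyclic.

The polynomials of degree exactly $d$ are separated by the sign of the leading coefficient, so Tresser's conjecture needs a convention. Part 1 fixes the sign and uses the whole line. Part 2 keeps the interval normalization of [BvS] and lets the degree drop.

Angles lie in $\mathbb R/2\pi\mathbb Z$, and $\sigma(\tau)=d\tau$. A *portrait* $\mathfrak p$ is a nonempty finite set of angles $E$ with $\sigma(E)=E$, together with an equivalence relation on $E$ without singleton classes. Its *wake* $W(\mathfrak p)$ is the set of polynomials for which the rays with angles in $E$ are smooth, land at repelling points, and land together exactly when their angles are equivalent.

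**Theorem C.** If $\mathcal W$ is any union of wakes, then $\mathcal C_d\setminus\mathcal W$ is acyclic. The same holds within the real slices of $\mathcal P_d$ defined in §2.

For example, the maps in $\mathcal C_d$ for which no two rays land at a common repelling periodic point form an acyclic set. Theorem A uses results of [G], stated in §6. Theorems B and C are independent of [G].

### Method

A surgery pushes any compact family in a wake out of $\mathcal C_d$ without leaving the wake. Alexander duality then gives Theorem C. As in Branner–Douady [BD] and Epstein–Yampolsky [EY], the dilatation is placed in invariant escaping sectors.

The obstacle is that straightening is discontinuous in higher degree [DH, I]. We replace it by a continuous approximate straightening, which suffices because wakes are open. This step adapts Browder's approximation of fixed points of nonexpansive maps [Br].

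## 2. Rays and wakes

Choose $u$ with $u^{d-1}=\pm1$. Let $L=u\mathbb R$, ordered as $\mathbb R$, and let $\iota$ be the reflection in $L$. The *real slice* $\mathcal P_d^\iota$ consists of the maps in $\mathcal P_d$ commuting with $\iota$. The coordinate $z=ux$ identifies it with the centered real polynomials with leading coefficient $\pm1$.

In §§2–5, $\mathcal P$ denotes $\mathcal P_d$ or a real slice, so $\mathcal P\cong\mathbb R^n$, and $\mathcal C=\mathcal P\cap\mathcal C_d$. In a real slice, all dynamical systems and conjugacies are required to commute with $\iota$.

Let $G_f$ be the Green function and $M(f)$ its maximum over the critical points. The function $M$ is continuous and proper, and $\mathcal C=\{M=0\}$ [BH].

Let $\psi_f(\rho+i\tau)$ be the point of potential $\rho>0$ on the gradient line coming from infinity at angle $\tau$. It is defined on the set $\Delta_f$ of those $\rho+i\tau$ for which this line meets no critical point of $G_f$ at potentials $\ge\rho$. Thus $\Delta_f\supset\{\rho>M(f)\}$. The map $(f,\zeta)\mapsto\psi_f(\zeta)$ has open domain, is continuous, is univalent in $\zeta$, and satisfies $f(\psi_f(\zeta))=\psi_f(d\zeta)$. The ray $\tau$ is *smooth* if it is defined for all $\rho>0$.

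The first lemma is the usual stability of periodic rays, with a sector added.

**Lemma 1.** Suppose the periodic ray $\theta$ of $f_0$ is smooth and lands at a repelling point. Given $\rho_*>0$, there is $\delta>0$ such that, for $f$ near $f_0$,
$$\Sigma=\{\rho+i\tau:\ 0<\rho\le\rho_*,\ |\tau-\theta|\le\delta\rho\}\subset\Delta_f.$$
Moreover $\psi_f$ extends to $\Sigma\cup\{i\theta\}$, continuously in $(f,\zeta)$, and $\psi_f(i\theta)$ is a repelling periodic point.

*Proof.* Let $p$ be the period of $\theta$. Take a disc $D$ about the landing point on which the local inverse $T_f$ of $f^p$ is a uniform contraction into $D$, for $f$ near $f_0$. Choose a small $\rho_0$ such that the ray of $f_0$ lies in $D$ at potentials $\le d^p\rho_0$.

By compactness, for small $\delta$ and $f$ near $f_0$, the set $\Sigma\cap\{\rho\ge\rho_0\}$ lies in $\Delta_f$, and its part with $\rho\le d^p\rho_0$ is mapped into $D$. Applying the iterates of $T_f$ continues $\psi_f$ to $\Sigma$ with nonzero derivative. Hence $\Sigma\subset\Delta_f$. Uniform contraction gives the continuous extension. ∎

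Repelling periodic points persist uniquely, so wakes are open.

For distinct equivalent angles $\alpha,\beta$ of $\mathfrak p$ and $f\in W(\mathfrak p)$, the *sector* $R(\alpha,\beta)$ is the open region bounded by these two rays that contains the angles in the positive arc $(\alpha,\beta)$. Their landing point is its *vertex*. The sector is an *ear* if $(\alpha,\beta)\cap E=\emptyset$. Ears are components of the complement of the closed rays of $E$, so distinct ears are disjoint.

**Lemma 2.** For every $f\in W(\mathfrak p)$, some ear contains a critical value.

*Proof.* This is the standard shortest-arc argument. Choose an equivalent pair with $(\alpha,\beta)$ shortest, and put $R=R(\alpha,\beta)$. A ray of $E$ inside $R$ would land either at the vertex or together with another ray of $E$ inside $R$. Both cases give a shorter arc, so $R$ is an ear.

Let $\alpha',\beta'\in E$ be the periodic preimages of $\alpha,\beta$. They are equivalent, and their closed ray pair contains no critical point. Suppose $R$ contains no critical value. Then the branch of $f^{-1}$ on $R$ adjacent to the ray $\alpha'$ is univalent and extends continuously to $\partial R$. By uniqueness of lifts, it maps $\partial R$ onto the ray pair $\alpha',\beta'$. So $(\alpha',\beta')$ is $d$ times shorter than $(\alpha,\beta)$, a contradiction. ∎

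## 3. Approximate straightening

Write $K_F(z)$ for the dilatation of $F$ at $z$. Let $X$ be a compact metric space. A family $(F_x)_{x\in X}$ of quasiregular maps of $\mathbb C$, continuous in $(x,z)$, is *tame* if the following hold.

- **(T1)** Outside a fixed disc centered at $0$, each $F_x$ agrees with an element of $\mathcal P$ and $|F_x(z)|\ge2|z|$.
- **(T2)** For each $x$ and all but finitely many $z$, the derivative $DF_{x'}(z')$ exists, is invertible and is jointly continuous for $(x',z')$ near $(x,z)$.
- **(T3)** There is $C$ with $\sum_{k\ge0}\log K_{F_x}(F_x^k(z))\le C$ for all $x$ and almost all $z$.

A quasiconformal map is *normalized* if it is conformal near infinity and equals $z+O(1/z)$ there. A *straightening* of $F_x$ is a polynomial $P=\varphi F_x\varphi^{-1}\in\mathcal P$, together with a normalized conjugacy $\varphi$.

**Lemma 3.** For a tame family and $0<t<1$, there are $P_{x,t}\in\mathcal P$ and normalized maps $\varphi_{x,t}$, continuous in $x$, such that:

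1. if $F_x$ is a polynomial, then $(P_{x,t},\varphi_{x,t})=(F_x,\mathrm{id})$;
2. if $x_k\to x$ and $t_k\to1$, then a subsequence of $(P_{x_k,t_k},\varphi_{x_k,t_k})$ converges to a straightening of $F_x$.

*Proof.* Write $F=F_x$. We solve the equation
$$\mu=t\,F^*\mu$$
for a Beltrami coefficient $\mu$. Let $\varrho$ be the hyperbolic distance in the unit disc. The value $F^*\mu(z)$ is the image of $\mu(F(z))$ under a $\varrho$-isometry that moves $0$ by $\log K_F(z)$. Multiplication by $t$ is $t$-Lipschitz for $\varrho$.

Put $\mu_0=0$ and $\mu_{j+1}=tF^*\mu_j$. Then $\varrho(\mu_{j+1},\mu_j)\le Ct^j$ almost everywhere, so $\mu_j$ converges to a solution $\mu$, uniformly in $x$ and $z$. Also
$$\varrho(0,\mu_{j+1}(z))\le\varrho(0,F^*\mu_j(z))\le\log K_F(z)+\varrho(0,\mu_j(F(z))).$$
By induction and (T3), both $\mu$ and $F^*\mu$ are within distance $C$ of $0$, independently of $t$. By (T1) they vanish outside a fixed disc.

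By (T2), if $x_k\to x$ then each $\mu_j$ for $x_k$ converges almost everywhere to $\mu_j$ for $x$. For fixed $t$, the same follows for $\mu$ and for $F^*\mu=\mu/t$. Hence the normalized maps $\varphi$ and $\tilde\varphi$ with coefficients $\mu$ and $F^*\mu$ depend continuously on $x$. Set
$$P_{x,t}=\varphi\circ F\circ\tilde\varphi^{-1},\qquad\varphi_{x,t}=\varphi.$$
The map $P_{x,t}$ is entire and equals $z^d+O(z^{d-2})$ at infinity. The construction respects $\iota$. So $P_{x,t}\in\mathcal P$. If $F$ is holomorphic then $\mu=0$, which gives (1).

For (2), the maps $\varphi$ and $\tilde\varphi$ range in a compact family. Since $F^*\mu$ stays in a compact subset of the disc, $\varrho(\mu,F^*\mu)=O(1-t)$. Thus the dilatation of the normalized map $\varphi\tilde\varphi^{-1}$ tends to $1$. Along a subsequence, $\varphi$ and $\tilde\varphi$ therefore have the same limit, and this limit conjugates $F_x$ to $\lim P_{x_k,t_k}$. ∎

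Taking $t$ close to $1$ and using compactness gives the form we need.

> **(∗)** Let $X_1,\dots,X_m\subset X$ be closed. Suppose the open set $O_j\subset\mathcal P$ contains every straightening of $F_x$ for every $x\in X_j$. Then there is a continuous map $x\mapsto P_x\in\mathcal P$ that sends each $X_j$ into $O_j$, with $P_x=F_x$ whenever $F_x$ is a polynomial.

**Lemma 4.** Let $\mathcal K\subset\mathcal P$ be compact and $A>0$. There is a tame family $F_{f,a}$, for $f\in\mathcal K$ and $a$ between $1$ and $A$, with $F_{f,1}=f$. Every straightening $P$ of $F_{f,a}$ is conjugate to $f$ and has $M(P)=aM(f)$.

*Proof.* Choose increasing diffeomorphisms $\lambda_a$ of $(0,\infty)$, smooth in $a$, with $\lambda_1=\mathrm{id}$. Require that $\lambda_a(\rho)=\rho$ for $\rho\le1+\max_{\mathcal K}M$, and that $\lambda_a(\rho)=a\rho$ for large $\rho$. Let $\Phi$ send $\psi_f(\rho+i\tau)$ to $\psi_f(\lambda_a(\rho)+i\tau)$ for $\rho>M(f)$, and be the identity elsewhere. Put $F_{f,a}=\Phi f\Phi^{-1}$.

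This map equals $f$ outside a compact range of positive potentials, and each orbit visits that range a bounded number of times. So the family is tame. For a straightening, $G_P\circ\varphi\circ\Phi=aG_f$ near infinity, and hence everywhere. ∎

**Corollary 5.** The space $\mathcal P\setminus\mathcal C$ has the homology of $S^{n-1}$.

*Proof.* Let $0\le r<r'$. By Lemma 4 with $A$ large and (∗), any relative cycle of the pair $(\{M>r\},\{M>r'\})$ can be deformed, as a relative cycle, into $\{M>r'\}$. So all inclusions between these sets are homology isomorphisms. Since $M$ is continuous and proper, these sets are interleaved with complements of large balls. ∎

## 4. The surgery

Fix a portrait $\mathfrak p$ on $E$, a compact set $\mathcal K\subset W(\mathfrak p)$, and $\varepsilon>0$. Put
$$r=r(f)=M(f)+\varepsilon.$$
Fix sectors $R_1,\dots,R_m$ of $\mathfrak p$. For each $f\in\mathcal K$, let $U_1,\dots,U_m$ be pairwise disjoint sets such that:

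- $U_j$ is a union of components of $f^{-1}(R_j)$ and meets no ray of $E$;
- $\{(f,z):z\in U_j\}$ is open and closed in $\{(f,z):f(z)\in R_j\}$.

The second condition is automatic when $\mathcal K$ is a point. In a real slice, we assume that $\mathfrak p$, these data, and the times $s_j$ below are symmetric under $\iota$.

**Proposition 6.** There are Jordan domains $V_j\subset R_j\cap\{G_f<r\}$ and flows $g_j^s$ on $\mathbb C$, equal to the identity off $R_j$ and depending continuously on $f$, with the following properties. For $\mathbf s\in[0,\infty)^m$ put
$$F_{f,\mathbf s}=g_j^{s_j}\circ f\ \text{ on }U_j,\qquad F_{f,\mathbf s}=f\ \text{ elsewhere.}$$

**(a)** The set $R_j\setminus V_j$ is forward invariant under the flow $g_j^s$. Every point of $R_j$ eventually enters and stays in $R_j\setminus\overline{V_j}$.

**(b)** All points of $R_j\setminus V_j$ and of $\{G_f\ge r\}$ tend to infinity under $F_{f,\mathbf s}$.

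**(c)** For every $S$, the family $F_{f,\mathbf s}$ with $f\in\mathcal K$ and $\mathbf s\in[0,S]^m$ is tame. All its straightenings lie in $W(\mathfrak p)$.

**(d)** In a real slice, if $\iota R_j=R_j$, then $V_j\cap L=R_j\cap L\cap\{G_f<r\}$. The flow moves the points of the half-line $R_j\cap L$ weakly away from the vertex.

*Proof.* All constants are uniform on $\mathcal K$.

**Step 1. An invariant escaping set.** Fix a smooth concave nondecreasing function $\chi:[0,\infty)\to[0,1]$ with $\chi(x)=x$ near $0$ and $\chi=1$ on $[2,\infty)$. For a finite set $A$ of angles, put $b_A(\tau)=\chi(N\operatorname{dist}(\tau,A))$. Here $N$ is large; in particular, distinct points of $\sigma^{-1}(E)$ are more than $4/N$ apart. Define
$$\mathcal E=\psi_f\{\rho+i\tau:\ \rho>0,\ \rho\ge r\,b_E(\tau)\}.$$

To see that this is defined, note that $\rho\ge r$ implies $\rho>M(f)$. If instead $r\,b_E(\tau)\le\rho<r$, concavity gives $\operatorname{dist}(\tau,E)\le2\rho/(N\varepsilon)$, and Lemma 1 applies for large $N$.

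Concavity also gives $b_E(d\tau)\le d\,b_E(\tau)$. Hence $f(\mathcal E)\subset\mathcal E$.

**Step 2. A holomorphic vector field.** Consider one sector $R=R(\alpha,\beta)$ with vertex $z_0$, and write $b=b_{\{\alpha,\beta\}}$. The curve
$$\tau\mapsto\psi_f(r\,b(\tau)+i\tau),\qquad\alpha\le\tau\le\beta,$$
is a Jordan curve through $z_0$ and is smooth away from $z_0$. It bounds a domain $V\subset R\cap\{G_f<r\}$, and
$$R\setminus V=\psi_f\{\alpha<\tau<\beta,\ \rho\ge r\,b(\tau)\}\subset\mathcal E.$$

Let $w$ map $V$ conformally onto the right half-plane $\mathbb H$. Normalize it to send $z_0$ to $\infty$, and the two boundary points whose angles trisect $(\alpha,\beta)$ to $\pm i$.

By Lemma 1, the parametrized boundary curve depends continuously on $f$. By Radó's theorem [P, Chapter 2], so does $w^{-1}$, uniformly on $\overline{\mathbb H}\cup\{\infty\}$. Away from $z_0$ the curve varies continuously in the $C^\infty$ sense, and the harmonic function $\operatorname{Re}w$ vanishes on it. By the boundary Schauder estimates and Hopf's lemma, $w$ is smooth on $\overline V\setminus\{z_0\}$, has nonzero derivative there, and its derivatives depend continuously on $f$.

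Define $Y=-\partial/\partial w$ on $\overline V\setminus\{z_0\}$. Along the boundary, $Y$ is an outward normal. Let $y(\tau)\in\mathbb C$ be this normal in the coordinate $\zeta=\rho+i\tau$. The boundary is the graph $\rho=r\,b(\tau)$, so
$$\operatorname{Re}y(\tau)>0.\tag{1}$$

**Step 3. Decay at the vertex.** We claim that there are $C,\gamma>0$ such that, with $t=\operatorname{dist}(\tau,\{\alpha,\beta\})$,
$$|y(\tau)|\le Ct^{1+\gamma},\qquad|y'(\tau)|\le Ct^\gamma.\tag{2}$$

Let $p$ be a common period of the angles in $E$, and $T$ the local inverse of $f^p$ at $z_0$. Near $\alpha$, the boundary of $V$ is $\psi_f(\zeta(t))$, where $\zeta(t)=i\alpha+(rN+i)t$. On it $T$ acts by $t\mapsto t/d^p$. The same holds near $\beta$. Since $T$ preserves orientation, it maps the part of $V$ near $z_0$ into $V$.

In the coordinate $\eta=1/w$, the map $T$ therefore extends by Schwarz reflection to a univalent map $\hat T$ on a fixed disc about $0$. It depends continuously on $f$. It preserves both halves of the imaginary axis and attracts them to $0$, so $\lambda=\hat T'(0)\in(0,1]$.

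Suppose $\lambda=1$. Then $\pm i$ are attracting directions of a parabolic germ, and there is a repelling direction between them in $\mathbb H$. A backward orbit of $\hat T$ in that direction is a nonconstant forward orbit of $f^p$ converging to $z_0$. This is impossible, because $z_0$ is repelling. So $\lambda<1$, uniformly on $\mathcal K$ by compactness.

Let $\kappa=\eta+O(\eta^2)$ be the Koenigs coordinate of $\hat T$. It depends continuously on $f$. We have
$$Y=\eta^2\,\partial_\eta=\kappa^2v(\kappa)\,\partial_\kappa,$$
with $v$ holomorphic and uniformly bounded near $0$. Let $k(t)$ be the value of $\kappa$ at $\psi_f(\zeta(t))$. Then $k$ is smooth, $k$ and $k'$ do not vanish, and $k(t/d^p)=\lambda k(t)$.

It follows that $|k(t)|\le Ct^\gamma$. The functions $k/(tk')$ and $kk''/(k')^2$ are invariant under $t\mapsto t/d^p$, and so are bounded. Finally,
$$y=(rN+i)\,\frac{k^2v(k)}{k'}.$$
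This formula and its derivative give (2) near $\alpha$. The end $\beta$ is the same, and away from the ends (2) follows from compactness.

**Step 4. The flow.** Fix a smooth function $\xi:[1,\infty)\to[0,1]$ with $\xi(1)=1$ and $\xi=0$ on $[2,\infty)$. On $R\setminus V$ define, in the coordinate $\zeta$,
$$Y(\rho+i\tau)=\xi\Big(\frac{\rho}{r\,b(\tau)}\Big)\,y(\tau).$$
Put $Y=0$ off $R$. Then $Y$ is locally Lipschitz on $\mathbb C\setminus\{z_0\}$. It vanishes near every point of $\partial R\setminus\{z_0\}$, and also where $G_f\ge2r$. On its support in $R\setminus V$ we have $t\asymp\rho$. By (1) and (2),
$$\operatorname{Re}Y\ge0,\qquad|Y|\le C\rho,\qquad|DY|\le C\rho^\gamma\qquad\text{on }R\setminus V.\tag{3}$$

No trajectory reaches $z_0$ in finite time, in either direction, because $\dot w=-1$ in $V$ and $|\dot\rho|\le C\rho$ in $R\setminus V$. So $Y$ generates a flow $g^s$ of homeomorphisms fixing $z_0$. Every trajectory in $V$ exits transversally and never returns. This proves (a). The construction is canonical, so it respects $\iota$. If $\iota R=R$, the only $\iota$-fixed angle in $(\alpha,\beta)$ is the midpoint, where $b=1$. This gives (d).

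Each trajectory meets $\partial V$ at most once, and $Y$ is smooth up to $\partial V\setminus\{z_0\}$ from both sides. By the variational equation and dominated convergence, $Dg^s(z)$ exists and is continuous in $(f,s,z)$ for $z\ne z_0$. The same equation gives
$$\log K_{g^s}(z)\le2\int_0^s|\bar\partial Y|(g^{u}(z))\,du.$$
Using (3), we get the following for $0\le s\le S$, with $C$ now depending on $S$.

- $\log K_{g^s}\le C$ on $\mathbb C\setminus\{z_0\}$.
- $g^s$ is conformal near $z$ if $g^s(z)\in V$, since the trajectory has then stayed in $V$.
- If $z\in R\setminus V$, then $G_f(g^s(z))\ge G_f(z)$ and $\log K_{g^s}(z)\le C\,G_f(z)^\gamma$.

In particular the maps $g^s$ are uniformly quasiconformal. They are therefore jointly continuous at $z_0$ as well.

**Step 5. Tameness.** Write $F=F_{f,\mathbf s}$. The maps $F$ are quasiregular and jointly continuous, and they satisfy (T1) and (T2). The exceptional points in (T2) are the critical points of $f$ and the preimages of the vertices.

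We claim that
$$f(\mathcal E\cap U_j)\subset R_j\setminus V_j.\tag{4}$$
Let $R_j=R(\alpha,\beta)$ and $z=\psi_f(\rho+i\tau)\in\mathcal E\cap U_j$. If $\rho\ge r$, the claim is clear. Otherwise the nearest angle $\theta\in E$ is within $2/N$ of $\tau$.

Let $I$ be the component of $\sigma^{-1}((\alpha,\beta))$ containing $\tau$. The gradient line above $z$ lies in $f^{-1}(R_j)$, and hence in $U_j$. So $U_j$ contains all points of high potential with angle in $I$. Since $U_j$ misses the ray $\theta$, we have $\theta\notin I$. By the choice of $N$, the angle $\theta$ is then an endpoint of $I$. Thus $\sigma\theta\in\{\alpha,\beta\}$, and $b_{\{\alpha,\beta\}}(d\tau)\le d\,b_E(\tau)$. This proves (4).

By (4) and Step 4, $F(\mathcal E)\subset\mathcal E$. For $z\in\mathcal E$ we have
$$G_f(F(z))\ge d\,G_f(z),\qquad\log K_F(z)\le C\,G_f(z)^\gamma,$$
and $K_F(z)=1$ if $G_f(z)\ge2r$. This gives (b).

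Apart from finitely many points, $K_F(z)=1$ whenever $F(z)\notin\mathcal E$. So the sum in (T3) consists of one bounded term, at the step where the orbit enters $\mathcal E$, and terms dominated by a bounded geometric series. Hence the family is tame.

**Step 6. The portrait persists.** The map $F$ agrees with $f$ near every point of every ray of $E$, and at the landing points. Let $P=\varphi F\varphi^{-1}$ be a straightening. Near infinity, $\varphi\circ\psi_f=\psi_P$.

The $\varphi$-images of the rays of $E$ are permuted by $P$, contain no critical point of $P$, and agree near infinity with the rays of $P$ at the same angles. So they are these rays, and they are smooth. They land in the pattern $\mathfrak p$.

For $\theta\in E$, the points $\psi_f(d^{-pk}+i\theta)$ converge exponentially fast to the landing point as $k\to\infty$. Since $\varphi$ is Hölder, their images form a nonconstant backward orbit of $P^p$ converging exponentially fast to a fixed point. Such a fixed point is repelling. Hence $P\in W(\mathfrak p)$. ∎

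## 5. Proof of Theorem C

**Proposition 7.** For every wake $W\subset\mathcal P$, the singular homology $H_*(W,W\setminus\mathcal C)$ vanishes.

*Proof.* In a real slice, $W$ is a finite disjoint union of wakes of $\iota$-invariant portraits on $E\cup\iota E$. So we may assume the portrait is invariant.

Take a relative cycle with compact support $\mathcal K\subset W$, whose boundary has compact support $\mathcal K_0\subset W\setminus\mathcal C$. Choose $\varepsilon>0$ with $M\ge\varepsilon$ on $\mathcal K_0$. Apply Proposition 6 to all the ears $R_j$, with $U_j=f^{-1}(R_j)$ and a common time $s$. Then $F_{f,s}=g^s\circ f$, where $g^s$ is the composition of the flows. The critical values of $F_{f,s}$ are the $g^s$-images of those of $f$.

If $f\in\mathcal K_0$, then $f$ has a critical value of potential $dM(f)\ge M(f)+\varepsilon=r$. This point is in no $V_j$. By (a) and (b), $F_{f,s}$ has an escaping critical value for every $s\ge0$.

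Every $f\in\mathcal K$ has a critical value in some ear, by Lemma 2. By (a), the flow carries it into $R_j\setminus\overline{V_j}$. This persists for nearby $f$ and for later times. By compactness there is $S$ such that every $F_{f,S}$ has an escaping critical value.

Having an escaping critical value is a conjugacy invariant. By (c) and (∗), there is a homotopy $\mathcal K\times[0,S]\to W$ that starts at the inclusion, keeps $\mathcal K_0$ outside $\mathcal C$, and ends outside $\mathcal C$. So the cycle represents zero. ∎

The intersection of two wakes is a finite disjoint union of wakes, indexed by portraits on the union of the two angle sets. Thus the finite disjoint unions of wakes form a class closed under intersection, and Proposition 7 holds for each member. By Mayer–Vietoris and induction it holds for every finite union of wakes. Since cycles have compact support,
$$H_*(\mathcal W,\mathcal W\setminus\mathcal C)=0$$
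for every union of wakes $\mathcal W$.

The set $X=\mathcal C\setminus\mathcal W$ is compact and contains $z^d$. Its complement is $(\mathcal P\setminus\mathcal C)\cup\mathcal W$. By excision, $H_*(\mathcal P\setminus X,\mathcal P\setminus\mathcal C)=0$. By Corollary 5, $\mathcal P\setminus X$ has the homology of $S^{n-1}$. Alexander duality,
$$\check H^k(X)\cong\tilde H_{n-k-1}(\mathbb R^n\setminus X),$$
shows that $X$ is acyclic. ∎

## 6. Proof of Theorem A

A *landing class* is the set of angles of the smooth rays landing at one point. Let $\mathcal L(f)$ be the closure of the set of edges of convex hulls of finite landing classes. Let $\mathcal L^{\rm p}(f)$ be its maximal perfect subset. We use three results of Gao [G].

- **(G1)** [Theorem 1.1] The function $h_{\rm core}$ is continuous on $\mathcal P_d$.
- **(G2)** [Theorem 6.1, Proposition 7.12] The endpoints of the nondegenerate chords of $\mathcal L^{\rm p}(f)$ form a set of dimension $\dim_HB(f)$.
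- **(G3)** [Propositions 7.8 and 7.12, with their proofs] If $h_{\rm core}(f)>s\ge0$, there is a Cantor set $\Lambda$ of pairwise disjoint nondegenerate chords whose endpoints have dimension greater than $s/\log d$. It has a dense sequence $\ell_1,\ell_2,\dots$ of distinct chords, each joining two periodic angles whose smooth rays land together at a repelling point.

In (G3), $\Lambda$ is the set of ray pairs of a conformal horseshoe, and the $\ell_k$ are those with periodic itineraries.

**Lemma 8.** If $f\in\mathcal C_d$ and $h_{\rm core}(f)>s\ge0$, then $f$ lies in a wake $W$ with $h_{\rm core}>s$ on $W\cap\mathcal C_d$.

*Proof.* Take $\Lambda$ from (G3). Let $\mathfrak p_k$ be the landing pattern of $f$ on the orbits of the endpoints of $\ell_1,\dots,\ell_k$. If the lemma fails, there are $g_k\in W(\mathfrak p_k)\cap\mathcal C_d$ with $h_{\rm core}(g_k)\le s$. A subsequence converges to some $g\in\mathcal C_d$, and $h_{\rm core}(g)\le s$ by (G1).

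Every periodic ray of $g$ lands at a repelling or parabolic point, and its landing class is finite [M, §18]. There are finitely many parabolic points. By Lemma 1, for all but finitely many $j$ the two rays of $\ell_j$ land together for $g$. Discard the other chords. The remaining $\ell_j$ are still dense in $\Lambda$.

Each remaining $\ell_j$ is an edge of the convex hull of its landing class. Indeed, if it were a diagonal, some nearby $\ell_i$ with endpoints outside that finite class would meet the hull. This is impossible, since distinct landing classes have disjoint hulls.

Hence $\Lambda\subset\mathcal L(g)$. As $\Lambda$ is perfect, $\Lambda\subset\mathcal L^{\rm p}(g)$. Now (G2) gives $h_{\rm core}(g)>s$, a contradiction. ∎

*Proof of Theorem A(1).* By Lemma 8, the set $X_s=\{f\in\mathcal C_d:h_{\rm core}(f)\le s\}$ is $\mathcal C_d$ minus a union of wakes. It is acyclic by Theorem C.

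For $f\in\mathcal P_d$, Branner–Hubbard stretching [BH] gives a path $f_a$, $0<a\le1$, with $f_1=f$ and $M(f_a)=aM(f)$. The conjugacies preserve rays and their angles, so $B(f_a)=B(f)$. The closure of this path is connected, meets $\mathcal C_d$, and has constant core entropy by (G1). So the sublevel set in $\mathcal P_d$ is connected. ∎

*Proof of Theorem A(2).* Write $h=h_{\rm core}$ and $t=h(f)$. If $t=0$, take $\mathcal V=X_0$. Otherwise fix $n$, and put $t_j=jt/n$ and $f_n=f$.

Given $f_j$ with $h(f_j)=t_j$ and $j\ge1$, let $D_j$ be its component in $X_{t_j}\cap\{h\ge t_{j-1}\}$. Since $X_{t_j}$ is a continuum containing $z^d$, the boundary bumping theorem gives $f_{j-1}\in D_j$ with $h(f_{j-1})=t_{j-1}$. Put $D_0=X_0$.

For rationals $a<b$ with $(a,b)\cap[0,t]\ne\emptyset$, let $\mathcal V_n(a,b)$ be the union of those $D_j$ on which $h$ takes a value in $[a,b]$. It is a continuum. Along a diagonal subsequence, these converge in the Hausdorff metric to continua $\mathcal V(a,b)$, and $\bigcup_jD_j$ converges to a continuum $\mathcal V$ containing $f$ and $z^d$. We have
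$$\mathcal V\cap\{a<h<b\}\subset\mathcal V(a,b)\subset\mathcal V\cap\{a\le h\le b\}.$$
So each fibre of $h:\mathcal V\to[0,t]$ is a nested intersection of continua. ∎

## 7. Proof of Theorem B

In this section $\mathcal P$ is a real slice and $h$ denotes topological entropy on the relevant real interval. We use the following known facts.

- Entropy is continuous on $C^\infty$ interval maps (Misiurewicz and Yomdin; see [MTr]). This applies to $\mathcal Q_d$, and to $\mathcal P$ acting on the extended line.
- If an interval map $f$ has entropy greater than $s\ge0$, there are $m,N$ with $\log(N-2)>ms$ and disjoint closed intervals $I_1<\dots<I_N$, each mapped over all of them by $f^m$ (Misiurewicz; see [ALM, §4.3]).
- For any polynomial, all but finitely many periodic points are repelling and are landing points of a smooth periodic ray.

For connected Julia sets, the landing statement is Douady's theorem [M, §18]. In general it follows from Levin–Przytycki [LP]: the angles of the smooth or broken rays landing at a repelling point form a nonempty set, which is finite unless it contains the angle of a ray through an escaping critical point. Only finitely many periodic rays are broken.

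We also use a consequence of the Mayer–Vietoris sequence in Čech cohomology.

> **(∗∗)** If $h$ is continuous on an acyclic space, and $\{h\le s\}$ and $\{h\ge s\}$ are connected, then $\{h=s\}$ is connected.

### 7.1. Real portraits

Call a portrait *real* if each class is $\iota$-invariant and no angle is fixed by $\iota$. For $f\in W(\mathfrak p)\subset\mathcal P$, its landing points $x_1<\dots<x_k$ lie on $L$. Their order is determined by the nesting of the ray pairs $\{\theta,\iota\theta\}$. So the permutation that $f$ induces on them depends only on $\mathfrak p$. We say that $\mathfrak p$ *forces entropy above $s$* if every continuous interval map realizing this permutation has entropy greater than $s$.

**Lemma 9.** Suppose $f\in\mathcal P$ has entropy greater than $s\ge0$ on a closed invariant interval $I$ of the extended line. Then $f\in W(\mathfrak p)$ for a real portrait that forces entropy above $s$ and has its landing points in the interior of $I$.

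*Proof.* Take intervals $I_1,\dots,I_N\subset I$ as above. For $1<i<N$, choose periodic points $p_i,q_i\in I_i$ with $f^m(p_i)\in I_1$ and $f^m(q_i)\in I_N$. There are infinitely many choices. So we may assume that their orbits lie in the interior of $I$, are repelling, and receive smooth periodic rays whose angles are not fixed by $\iota$.

Let $E$ be generated under $\sigma$ and $\iota$ by one such angle for each point, and let $\mathfrak p$ be its landing pattern. For any map realizing the same permutation, the $N-2$ intervals between $p_i$ and $q_i$ form a horseshoe for the $m$-th iterate. ∎

Let $\mathfrak p$ be real and $f\in W(\mathfrak p)$. Put $y_i=f(x_i)$. Let $1=i_0<\dots<i_\ell=k$ be the local extrema of the sequence $(y_i)$, including its two ends. They are alternately maxima and minima. The piecewise linear interpolation has $\ell$ laps, so
$$\log\ell>s\quad\text{if $\mathfrak p$ forces entropy above $s$.}\tag{5}$$

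Suppose $i=i_j$ is a maximum. Let $R_j$ be the symmetric sector with vertex $y_i$ that contains the half-line $(y_i,\infty)$ and contains no ray of $E$ landing at $y_i$. Since $f'(x_i)\ne0$, exactly one component $J_j$ of $\{x\in L:f(x)>y_i\}$ has $x_i$ as an endpoint. Let $U_j$ be the component of $f^{-1}(R_j)$ containing $J_j$. For a minimum, reverse the inequalities.

**Lemma 10.** We have $J_0<\dots<J_\ell$ and $U_j\cap L=J_j$. The sets $U_j$ are pairwise disjoint and meet no ray of $E$.

*Proof.* The interval $J_j$ contains neither neighbour of $x_{i_j}$, so it lies in one component of $L\setminus\{x_1,\dots,x_k\}$. The domain $U_j$ is symmetric and simply connected. So $U_j\cap L$ is connected, and it equals $J_j$.

A ray of $E$ meeting $U_j$ would lie in $U_j$, and its image would lie in $R_j$. By the choice of $R_j$, the image would land inside $R_j$. The ray itself would then land in $U_j\cap L=J_j$, which is impossible.

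The symmetric ray pairs therefore separate $U_j$ from $U_{j'}$, unless $J_j$ and $J_{j'}$ lie in the same interval $(x_i,x_{i+1})$. In that case one of $i,i+1$ is a maximum and the other is a lower minimum. Then $R_j\cap R_{j'}=\emptyset$. This gives both disjointness and the ordering. ∎

### 7.2. The whole line

By Lemma 9 and Theorem C, the set $\mathcal C\cap\{h\le s\}$ is acyclic for each $s\ge0$. Put $\Omega_s=\{f\in\mathcal P:h(f)>s\}$, an open set.

**Claim.** For $s\ge0$, the set $\mathcal C\cap\Omega_s$ lies in one path component of $\Omega_s$.

Say that a real map has an *$\ell$-horseshoe* if there are $t_0<\dots<t_\ell$ whose images are alternately above $t_\ell$ and below $t_0$. This property is open, is invariant under real conjugacy, and implies $h\ge\log\ell$.

Let $f\in\mathcal C\cap\Omega_s$. Take $\mathfrak p$ from Lemma 9 and choose $t_j\in J_j$. Apply Proposition 6 with $\mathcal K=\{f\}$ and the data of Lemma 10. Take $\varepsilon$ so large that the interval $L\cap\{G_f<r\}$ contains all the $t_j$. By (a) and (d), for large times $F_{f,\mathbf s}$ sends the $t_j$ alternately to the two sides of this interval. By (∗), a path in $W(\mathfrak p)\subset\Omega_s$ joins $f$ to a polynomial $P$ with an $\ell$-horseshoe. By (5), $\log\ell>s$.

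We may now use unnormalized real polynomials with the given leading sign, because normalization by an increasing affine conjugacy is continuous. Let $t_0<\dots<t_\ell$ now denote horseshoe points of $P$, and fix $c\in(t_0,t_\ell)$. Replace each pair of non-real roots of $P-c$ by a real double root away from the $t_j$, and then perturb. This gives a polynomial $q$ with $d$ simple real roots, with the same leading coefficient and the same signs at the $t_j$ as $P-c$.

For large $A$, the whole segment from $P$ to $Aq$ has an $\ell$-horseshoe at the points $t_j$. The polynomials with $d$ simple real roots and the given leading coefficient form a path-connected set. Join $q$ within it to a fixed $q_*$. Multiplied by any sufficiently large $A$, every polynomial on this compact path has a $d$-horseshoe. So $f$ is joined in $\Omega_s$ to the normalization of $Aq_*$ for all large $A$. This proves the claim.

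Next let $s>0$ and $f,f'\in\mathcal C\cap\{h\ge s\}$. For $0<\delta<s$, join them by a path $\gamma$ in $\Omega_{s-\delta}$. Apply Lemma 4 to $\gamma$ with $A$ small, and then (∗). We obtain a map from the rectangle $[0,1]\times[A,1]$ into $\Omega_{s-\delta}$. It equals $\gamma$ on the side $a=1$ and satisfies $M<\delta$ on the other three sides.

Those three sides join $f$ to $f'$ in $\{h>s-\delta,\ M<\delta\}$. A Hausdorff limit as $\delta\to0$ is a continuum in $\mathcal C\cap\{h\ge s\}$ containing $f$ and $f'$. So this set is connected. By (∗∗), every isentrope in $\mathcal C$ is connected.

As in §6, the closure of a stretching path joins any $f\in\mathcal P$ to $\mathcal C$ within its isentrope. Finally, the group of increasing affine maps is connected. This proves Theorem B(1). ∎

### 7.3. Maps of the interval

Let $\mathcal A_d$ be the affine space of real polynomials of degree at most $d$ that agree with $e$ at $\pm1$. Then $\mathcal Q_d$ is a compact convex subset. Let $\mathcal A$ be one of the two open half-spaces of maps of degree exactly $d$. Each $q\in\mathcal A$ corresponds continuously, by an increasing affine conjugacy, to a map $f$ in a real slice with two marked points $a_-<a_+$ on $L$.

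The principle (∗) also holds in $\mathcal A$. Suppose a tame family has continuously varying marked points $a_\pm$ on which it acts by $e$. Rescale $P_{x,t}$ so that the points $\varphi_{x,t}(a_\pm)$ become $\pm1$. Then add the polynomial of degree at most one that restores the boundary values. By Lemma 3, the result is continuous in $x$, polynomials are unchanged, and all limits as $t\to1$ are rescaled straightenings.

**Sublevel sets.** Let $\mathfrak p$ be a real portrait whose permutation is not monotone. Let $W'(\mathfrak p)\subset\mathcal A$ be the open set where $f\in W(\mathfrak p)$ and all the $x_i$ lie in $(a_-,a_+)$. We show that
$$H_*\big(W'(\mathfrak p),\,W'(\mathfrak p)\setminus\mathcal Q_d\big)=0.\tag{6}$$

Take a relative cycle and an interior extremum $i$, say a maximum. Let $R$ be its sector from §7.1. Let $\Pi$ be the strip between fixed symmetric ray pairs of $E$ landing at $x_{i-1}$ and $x_{i+1}$. Then $f(\partial\Pi)$ misses $\overline R$, and no ray of $E$ in $\Pi$ maps into $R$. So $U=\Pi\cap f^{-1}(R)$ satisfies the hypotheses of Proposition 6 on the support of the cycle. Take $\varepsilon$ so large that $[a_-,a_+]\subset\{G_f<r\}$.

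The surgery does not change the map at $a_\pm$. On $L$ it only increases values that already exceed $y_i$. So if $f$ does not preserve $[a_-,a_+]$, neither does any $F_{f,s}$. By (a), (d) and compactness, there is $S$ such that no $F_{f,S}$ preserves this interval. Now (∗) gives (6).

Fix $s\ge0$. Let $O$ be the union of the sets $W'(\mathfrak p)$ over all real portraits forcing entropy above $s$. The Mayer–Vietoris argument of §5 gives $H_*(O,O\setminus\mathcal Q_d)=0$. By duality in the manifold $O$, the compactly supported Čech cohomology $H_c^*(O\cap\mathcal Q_d)$ vanishes. By Lemma 9,
$$O\cap\mathcal Q_d=\{q\in\mathcal Q_d\cap\mathcal A:h(q)>s\}.$$

This holds for both half-spaces, and $\mathcal Q_1$ is a single map of entropy zero. The long exact sequence for $\mathcal Q_{d-1}\subset\mathcal Q_d$ and induction on $d$ give $H_c^*(\mathcal Q_d\cap\{h>s\})=0$. Therefore $\mathcal Q_d\cap\{h\le s\}$ has the cohomology of $\mathcal Q_d$, and is acyclic.

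**Superlevel sets.** Let $Z_\ell\subset\mathcal Q_d$ be the set of maps taking the values $\pm1$ alternately at some $\ell+1$ points of $[-1,1]$. These sets are compact and nested, and $h\ge\log\ell$ on $Z_\ell$.

**Lemma 11.** Each $Z_\ell$ with $\ell\ge2$ is connected.

*Proof.* We use a weighted form of the classical parametrization of polynomials by their critical values. Let $q\in Z_\ell$ have $m\ge\ell$ laps. Write $q'=p\,\omega$. Here $p$ has degree $m-1$ and simple roots at the turning points, and $\omega$ is a polynomial with $\omega\ge0$ on $[-1,1]$. Put $\omega_u=(1-u)\omega+u$ for $0\le u\le1$.

Let $p$ vary among polynomials of degree $m-1$ with $m-1$ simple roots in $(-1,1)$ and the given leading sign. The roots cut $[-1,1]$ into $m$ laps. Consider the map
$$(u,p)\longmapsto\Big(u,\ \Big(\int_{\text{lap }j}|p|\,\omega_u\Big)_{j=1}^m\Big)\in[0,1]\times(0,\infty)^m.$$
It is a local homeomorphism. Indeed, a variation $\dot p$ in the kernel of its $p$-derivative has a zero inside every lap, so $\dot p=0$. It is also proper: upper bounds on the integrals bound $p$, and lower bounds keep $p$ and the laps from degenerating. Hence paths lift.

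So we can deform the weight to $1$ while keeping the turning values fixed, and then move all turning values outward to $\pm1$. This stays in $Z_\ell$ and ends at a Chebyshev polynomial $\pm T_m$.

If $m\ge\ell+2$, let the common height of the last two laps tend to zero. Any limit lies in the same component of $Z_\ell$ and has $m-2$ laps. Repeating the procedure, we reach $\pm T_m$ with $m\in\{\ell,\ell+1\}$. The parity of $m$ and the sign are determined by $e$. So every component of $Z_\ell$ contains the same map. ∎

Let $q\in\mathcal Q_d$ have $h(q)>s\ge0$. Work in the actual degree of $q$, with the corresponding $(f,a_-,a_+)$. Take $\mathfrak p$ from Lemma 9 and the data of Lemma 10.

Choose the surgery times as follows. If $J_j$ contains $a_-$ or $a_+$, put $s_j=0$; in this case $f(J_j)$ already contains the endpoint of $[a_-,a_+]$ lying in $R_j$. Otherwise $J_j\subset(a_-,a_+)$. For large $\varepsilon$ we can then let $s_j$ be the first time at which $g_j^{s_j}(f(J_j))$ reaches that endpoint.

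All the maps $F_{f,u\mathbf s}$ with $0\le u\le1$ preserve $[a_-,a_+]$ and act on its ends by $e$. Their rescaled straightenings lie in $\mathcal Q_d\cap\{h>s\}$. For $u=1$ they lie in $Z_\ell$, where $\log\ell>s$.

Let $\pi:\mathcal A_d\to\mathcal Q_d$ be a retraction. Apply (∗) with two open sets: the $\pi$-preimage of $\{h>s\}$, and, at $u=1$, the $\pi$-preimage of its component containing $Z_\ell$. Composing with $\pi$ shows that $q$ lies in that component. The sets $Z_\ell$ are connected and nested, so $\mathcal Q_d\cap\{h>s\}$ is connected.

For $s>0$, the set $\{h\ge s\}=\bigcap_{0\le t<s}\overline{\{h>t\}}$ is a nested intersection of compact connected sets, so it is connected. For $s=0$ it is all of $\mathcal Q_d$. Now (∗∗) completes the proof of Theorem B(2). ∎
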